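\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\I}{\mathcal I}
\newcommand{\ep}{\epsilon}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}
\DeclareMathOperator{\Var}{Var}

\title{Edge limits of non-integrable Gibbsian line ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study non-intersecting Brownian curves whose diffusion coefficients vary from curve to curve, subject only to uniform upper and lower bounds. Neighboring curves may also repel through inverse-square potentials. We prove that each of these Gibbs properties has exactly one line ensemble whose top curve follows a given parabola, up to an independent additive constant. This gives a black-box convergence theorem whose only input is one-point control of the top curve. As an application, $N$ such bridges with common endpoints converge at the edge in the KPZ $1/3:2/3$ scaling. The limit depends on the diffusion coefficients, and its one-point law need not be the GUE Tracy--Widom distribution.

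Existence, uniqueness and convergence are proved without comparison to a solvable model. The main observation is that the Langevin dynamics is concave in the partial sums of the curves, so that their expected curvature satisfies a sub-mean-value inequality.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}\label{S1}

\subsection{Preface}
The top curves among $N$ identical non-intersecting Brownian bridges converge to the parabolic Airy line ensemble \cite{PS,CH14}. The proof starts from the Karlin--McGregor formula, which fails as soon as the bridges have different diffusion coefficients. Such bridges are known as \emph{dissimilar vicious walkers}. Fisher and Gelfand \cite{FG} solved the problem for three walkers. For more walkers, the known solvable cases are one-parameter families attached to finite reflection groups \cite{Ha}. For general coefficients we know of no earlier result on the edge as $N\to\infty$, even on the order of its fluctuations.

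What survives in these models is a Gibbs property, and the theory of Gibbsian line ensembles suggests a program in two parts. The first is to deduce tightness of all curves from information on the top curve. This goes back to Corwin and Hammond \cite{CH14,CH16}. Dimitrov and Wu \cite{DW} made it a black box for random walks with convex interactions that decay faster than the inverse square. The second part is to identify the limit. Dimitrov and Matetski \cite{DM} showed that a Brownian Gibbsian ensemble is determined by the law of its top curve. Aggarwal and Huang \cite{AH} proved the much stronger statement that such an ensemble is an affine shift of the parabolic Airy line ensemble whenever its top curve approximates a parabola. This confirmed a conjecture of Okounkov, Sheffield, and Corwin and Hammond.

The proof in \cite{AH} is built on comparisons with Dyson Brownian motion. In other edge universality theorems, such as \cite{DFW} for ordered random walks and \cite{HZ,HXX} for the Airy$_\beta$ line ensemble, the limit is likewise that of a solvable model. These results leave open whether a Gibbs property and a parabola determine an edge limit when no solvable model has the same Gibbs property.

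We show that they do for an infinite-dimensional family of scale-invariant Gibbs properties. The family contains dissimilar vicious walkers, with no periodicity or other regularity in the diffusion coefficients. It also contains nearest-neighbor inverse-square repulsion, the borderline decay excluded in \cite{DW}. For each member we construct the edge limit, characterize it, and prove convergence to it.

\subsection{Main results}\label{S12}
Throughout, we fix $\Lambda\ge1$, \emph{masses} $m_k\in[\Lambda^{-1},\Lambda]$ and \emph{couplings} $g_k\in[0,\Lambda]$ for $k\in\N$. An \emph{interaction} is a sequence $U=(U_k)$ of convex non-increasing functions $\R\to[0,\infty]$ that are finite on $(0,\infty)$. Each interaction we use is either real-valued or \emph{hard}, meaning that $U_k=\infty$ on $(-\infty,0]$. The central example is the hard interaction
\[
U^*_k(y)=g_k\,y^{-2},\qquad y>0 .
\]
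When all $g_k$ vanish, $U^*$ only forbids intersections.

Take independent Brownian bridges $X_1,\dots,X_n$ on $[a,b]$ with deterministic endpoints, where $X_k$ has variance $1/m_k$ per unit time. Let $X_{n+1}$ be a deterministic continuous function, called the \emph{floor}. The \emph{box measure} for $U$ is the law of the bridges reweighted by
\begin{equation}\label{weight}
\exp\Big(-\sum_{k=1}^n\int_a^bU_k\big(X_k(t)-X_{k+1}(t)\big)\,dt\Big).
\end{equation}
We allow the floor $-\infty$, in which case the term $k=n$ is omitted. For hard $U$, the boundary data must be strictly ordered and curves may not touch. A line ensemble is \emph{$U$-Gibbs} if, for every interval $[a,b]$ and every $n$ smaller than the number of curves, the conditional law of its top $n$ curves on $[a,b]$ given everything else is the corresponding box measure. Weak convergence of ensembles refers to uniform convergence on compact subsets of $\N\times\R$.

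\subsubsection{Characterization and convergence for general ensembles}

\begin{theorem}\label{T1}
There is an $\N$-indexed line ensemble $\A=\A^{m,g}$ on $\R$ with the following properties.
\begin{enumerate}
\item[(i)] $\A$ is $U^*$-Gibbs, $\A(t)+t^2/2$ is stationary, and $\E\A_1(0)=0$.
\item[(ii)] Let $X$ be any $\N$-indexed $U^*$-Gibbs ensemble on $\R$ such that
\begin{equation}\label{hyp}
\frac{X_1(t)+t^2/2}{t}\to0\quad\text{in probability as }|t|\to\infty .
\end{equation}
Then $X$ has the law of $\A+\zeta$ for a real random variable $\zeta$ independent of $\A$.
\end{enumerate}
\end{theorem}

\begin{remark}
The interaction $U^*$ is invariant under Brownian scaling and under adding an affine function to all curves, so any downward parabola can be reduced to $-t^2/2$. If $m_k\equiv1$ and $g_k\equiv0$, then $\A$ is a rescaled and centered parabolic Airy line ensemble. In that case Theorem \ref{T1} follows from \cite{AH}, where the weaker error $o(t^2)$ is allowed. Our argument gives a new and short proof of the stationary statement conjectured in \cite{CH14}.
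\end{remark}

Next, let $X^N$ be a sequence of line ensembles satisfying the following assumptions.

\smallskip\noindent{\bf Assumption 1.} $X^N$ has $n_N\to\infty$ curves on $[-T_N,T_N]$, where $T_N\to\infty$, and is $U^N$-Gibbs for a hard interaction $U^N$.

\smallskip\noindent{\bf Assumption 2.} $U^N_k(y)\to g_ky^{-2}$ for all $k\in\N$ and $y>0$.

\smallskip\noindent{\bf Assumption 3.} $X_1^N(0)$ is tight, and for every $\ep>0$
\[
\lim_{|t|\to\infty}\limsup_{N\to\infty}\PP\big(|X_1^N(t)+t^2/2|>\ep|t|\big)=0 .
\]

\begin{theorem}\label{T2}
Under Assumptions 1, 2 and 3 the sequence $X^N$ is tight, and every subsequential limit has the law of $\A+\zeta$ with $\zeta$ independent of $\A$. In particular, $X^N-X_1^N(0)$ converges weakly to $\A-\A_1(0)$.
\end{theorem}

\begin{remark}
Assumption 3 is weaker than uniform one-point tightness around the parabola. Diffusive rescaling of a fixed interaction gives $U_k^N(y)=NU_k(\sqrt Ny)$, and then Assumption 2 says that $y^2U_k(y)\to g_k$ as $y\to\infty$. Thus the limit remembers only the masses and these tail coefficients. The decay condition of \cite{DW} corresponds to $g_k=0$. Unlike \cite{DW}, we work in continuous time and do not treat random walks.
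\end{remark}

\subsubsection{Application to dissimilar vicious walkers}
The \emph{watermelon} $\W^N$ consists of $N$ curves on $[-1,1]$ with interaction $U^*$, no floor, and all endpoints at $0$. It is defined as the limit of box measures whose endpoints tend to $0$, see Lemma \ref{melon}. For this model no one-point input is needed.

\begin{theorem}\label{T3}
Let $\rho_N=\E\W_1^N(0)$. There are $c,C>0$, depending only on $\Lambda$, such that $c\sqrt N\le\rho_N\le C\sqrt N$ for $N\ge2$. The ensembles
\begin{equation}\label{scaled}
\A^N_k(t)=\rho_N^{1/3}\big(\W_k^N(\rho_N^{-2/3}t)-\rho_N\big)
\end{equation}
converge weakly to $\A$, together with all moments of their finite-dimensional distributions.
\end{theorem}

On an interval of length $N$, this says that the top curves fluctuate on the scale $N^{1/3}$ over times of order $N^{2/3}$. These exponents do not depend on the masses, but the limit law does.

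\begin{theorem}\label{T4}
Let $g_k\equiv0$, $m_1=\ep$ and $m_k=1$ for $k\ge2$. If $\ep$ is small enough, then the law of $\A_1(0)$ is not an affine image of the GUE Tracy--Widom distribution.
\end{theorem}

The proofs follow the center of mass of the top $k$ curves instead of the $k$-th curve. This has two advantages. Its increments over a time $t$ have variance $O(t/k)$, whatever the boundary data. Moreover, in these variables the Langevin dynamics of the ensemble is a monotone equation with a concave nonlinearity. As a result, the expected curvature of a center of mass is at most its average along a random walk in the index and time variables. If this curvature exceeded that of the parabola somewhere, it would stay near its supremum along a suitably started walk. We use a Girsanov transformation to move the walk quickly in the time direction, and obtain a slope that is too large for its depth. Together with \eqref{hyp}, this forces all mean curves to be exact parabolas. A maximum principle then identifies the law.

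Several ingredients are borrowed. Coupled Langevin dynamics and the associated random walk are standard for gradient interfaces \cite{HS,FS}. That second derivatives of solutions of concave equations are subsolutions is the starting point of the Evans--Krylov theorem \cite{Ev,Kr}. Our smoothing estimate for the walk is a variant of the entropy method, compare \cite{BDKY}, and we use the time reversal argument of \cite{LZ}. The plan of first bounding the depth of the curves and then controlling their curvature is that of \cite{AH}. For another recent use of log-concavity in line ensembles, see \cite{HY}.

\subsection*{Outline}
Section \ref{S2} collects basic properties of box measures and states the watermelon estimates and the coupling lemma. In Section \ref{S3} we deduce Theorems \ref{T1}, \ref{T2} and \ref{T3} from three key lemmas, which are proved in Section \ref{S4}. Section \ref{S5} proves the coupling lemma. Section \ref{S6} proves the watermelon estimates and Theorem \ref{T4}.

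\section{Gibbsian line ensembles}\label{S2}

\subsection{Basic properties}\label{S21}
Constants $c,C>0$ depend only on $\Lambda$ unless a subscript says otherwise. Put $M_k=m_1+\dots+m_k$ and $M_0=0$. For an ensemble $X$ define
\[
\psi_k(t)=-\frac1{M_k}\sum_{j\le k}m_jX_j(t),\qquad \theta_k(t)=\psi_k(t)-\frac{t^2}2 .
\]
Thus $\theta_k$ is the depth of the $k$-th center of mass below the parabola. For ordered curves it increases with $k$. A bar denotes expectation, a prime denotes $\partial_t$, and $\delta_h^2f(t)=f(t+h)+f(t-h)-2f(t)$.

We use the following standard facts. A real log-concave variable $Z$ is constant or has a density, and satisfies $\PP(Z\ge\E Z)\ge1/e$. If $Z\ge0$, then $\|Z\|_p\le C_p\E Z$. Log-concavity is preserved by weak limits, and a tight family of log-concave laws has bounded moments of all orders.

\begin{lemma}\label{basic}
Box measures have the following properties.
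\begin{enumerate}
\item[(a)] They are stochastically increasing in the endpoints and the floor.
\item[(b)] Their finite-dimensional distributions are log-concave. For $p\ge1$, the centered $p$-th absolute moment of any finite linear combination of values is at most that for the free bridges. For combinations of time increments, it is at most that for free Brownian motions. In particular, centered increments of $X_k$ and of $\sqrt k\,\psi_k$ over a time $h$ have $L^p$ norm at most $C_p\sqrt h$.
\item[(c)] $\frac12\delta_h^2\psi_k(t)$ stochastically dominates a centered Gaussian of variance $h/(2M_k)$. In particular, $\bar\psi_k$ is convex and $\bar\theta_k''\ge-1$.
\item[(d)] Suppose $U_k^N(y)\to U_k^*(y)$ for all $k$ and $y\ne0$, and the boundary data converge uniformly to strictly ordered data. Then the box measures for $U^N$ converge weakly to that for $U^*$.
\end{enumerate}
\end{lemma}

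\begin{proof}
Free bridges with strictly ordered boundary data almost surely either remain strictly ordered or cross \cite[Corollary 2.9]{CH14}. Convex functions that converge pointwise on $(0,\infty)$ converge locally uniformly there. Hence the weights \eqref{weight} converge almost surely, which gives (d). In the same way every hard box measure is a limit of box measures with real-valued interactions.

For a real-valued interaction, replace the integral in \eqref{weight} by a Riemann sum. The density on the time grid is log-supermodular jointly in the curves and the boundary data, so the Holley--Preston inequality \cite{Pr} gives (a). The density is also a Gaussian density times a log-concave function, so (b) follows from Pr\'ekopa's theorem and \cite[Theorem 5.1]{BL}. Both statements pass to the limit.

For (c), resample the top $k$ curves on $[t-h,t+h]$. Removing their floor lowers them by (a). Without a floor their center of mass is independent of the gaps, and is a free bridge of variance $1/M_k$ per unit time.
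\end{proof}

\begin{definition}
An ensemble is \emph{tame} if its law is a weak limit of box measures for $U^*$.
\end{definition}

Tame ensembles inherit log-concavity, the bounds on increments in (b), and (c).

\begin{lemma}\label{closure}
Let $X$, indexed by $\N\times\R$, be a weak limit of box measures for hard interactions satisfying Assumption 2. Then $X$ is $U^*$-Gibbs.
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(d) it suffices to prove that $X_k(t)>X_{k+1}(t)$ almost surely for fixed $k$ and $t$. The gap is non-negative and log-concave, so otherwise it vanishes almost surely. The mean curves are differences of convex functions, hence locally Lipschitz. So the gap has mean $O(h)$ at the times $t\pm h$.

Let $Z=\frac12\delta_h^2\psi_k(t)$ and let $G$ be the Gaussian in Lemma \ref{basic}(c). Since $Z$ dominates $G$ and $\E Z=O(h)$, we have $\E|Z|\ge\E|G|-O(h)$. Now replace $X_k$ by $(m_kX_k+m_{k+1}X_{k+1})/(m_k+m_{k+1})$ in the definition of $Z$. This changes $Z$ by $O(h)$ in $L^1$. For free Brownian motions the new variable has variance
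\[
\frac h{2M_k^2}\Big(M_{k-1}+\frac{m_k^2}{m_k+m_{k+1}}\Big)=\lambda^2\Var G,\qquad\lambda<1 .
\]
Lemma \ref{basic}(b) gives $\E|Z|\le\lambda\E|G|+O(h)$. As $\E|G|$ is of order $\sqrt h$, this is a contradiction for small $h$.
\end{proof}

The next lemma is proved in Section \ref{S6}.

\begin{lemma}\label{melon}
The watermelon $\W^N$ exists, and $\E\W^N_k(t)=\bar x_k\sqrt{1-t^2}$ for numbers $\bar x_k$ depending on $N$. For $N\ge2$ and $k\le N$,
\[
\bar x_1\ge c\sqrt N,\qquad|\bar x_k|\le C\sqrt N,\qquad\bar x_1-\bar x_k\le Ck^{2/3}N^{-1/6}.
\]
\end{lemma}

Write $\psi^N_k$ for the functions $\psi_k$ of the ensemble \eqref{scaled}. Lemma \ref{melon} gives $\bar\psi_1^N(0)=0$ and $(\bar\psi_k^N)'(0)=0$. For $|t|\le\rho_N^{2/3}/2$ it gives
\begin{equation}\label{melonmean}
0\le\bar\psi_k^N-\bar\psi_1^N\le Ck^{2/3},\qquad\big|(\bar\psi^N_k)''(t)-1\big|\le C(k^{2/3}+t^2)N^{-2/3}.
\end{equation}
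Since $\A^N$ lives on an interval of length at most $CN^{1/3}$, Lemma \ref{basic}(b) gives
\begin{equation}\label{melonvar}
\|\psi_k^N(t)-\bar\psi_k^N(t)\|_p\le C_pN^{1/6}k^{-1/2}.
\end{equation}

\subsection{Soft approximations}\label{S22}
Choose bounded, continuous, non-increasing functions $u_k^\ep\ge0$ that increase, as $\ep\downarrow0$, to $6g_kv^{-4}$ for $v>0$ and to $\infty$ for $v<0$. Put $U_k^\ep(y)=\int_y^\infty(v-y)u_k^\ep(v)\,dv$. Then $U_k^\ep\to U_k^*$ away from $0$, and $(U^\ep_k)'$ is Lipschitz and \emph{concave}. We call box measures for $U^\ep$ \emph{soft}.

By Lemma \ref{basic}(d), finitely many tame ensembles can be approximated by soft box measures with a common $\ep$. By Lemma \ref{basic}(b) and (c), along such an approximation the functions $\bar\psi_k$ converge locally uniformly, and moments of suprema over compact sets converge. By convexity, bounds on $\bar\psi_k'$ persist on slightly smaller intervals, up to an arbitrarily small error. In Section \ref{S4} we always fix the scales first, and then choose a soft approximation for which all these errors are negligible.

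\subsection{Langevin coupling lemma}
Fix $T\ge2$, an integer $2\le K\le T^3$, a duration $0<\sigma_0\le T^3$ and $U=U^\ep$. Let $X$ be sampled from a soft box measure with at least $K$ curves on an interval containing $[-2T,2T]$. We evolve the values $X_k(t)$ with $k\le K$ and $|t|<T$ in an auxiliary time $\tau\in[-\sigma_0,0]$ by
\begin{equation}\label{SPDE}
\partial_\tau X_k=X_k''+\frac{U_{k-1}'(X_{k-1}-X_k)-U_k'(X_k-X_{k+1})}{m_k}+\sqrt{2/m_k}\,\dot w_k .
\end{equation}
Here $U_0=0$, and the $\dot w_k$ are independent space-time white noises, independent of the initial state. All other values are \emph{frozen}. The drift is a Lipschitz gradient. Hence \eqref{SPDE} has a unique continuous solution, which is stationary and reversible \cite{Fu,DPZ}. Define
\[
\xi_k(\tau,t)=\psi_k(\tau,t)-\bar\psi_k(t)-\big(\psi_k(-T)-\bar\psi_k(-T)\big),
\]
and define $\xi_k^X$ in the same way with $X_k$ in place of $\psi_k$. Let $\cN$ be the supremum of $|\xi^X_k|+\sqrt k\,|\xi_k|$ over $k\le K$, $|t|\le2T$ and all $\tau$.

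\begin{definition}\label{walk}
Given the evolution of $X$, let $Y_\sigma=(k_\sigma,B_\sigma)$, $\sigma\in[0,\sigma_0]$, be the following Markov process. It starts at a point $(k_0,t_0)$ with $k_0<K$ and $|t_0|<T$. The coordinate $B$ is a Brownian motion with generator $\partial_t^2$. The index jumps from $k$ to $k+1$ and to $k-1$ at the respective rates
\[
\kappa_k\frac{M_{k+1}}{M_km_{k+1}}\quad\text{and}\quad\kappa_k\frac{M_{k-1}}{M_km_k},\qquad\text{where }\kappa_k=U_k''\big((X_k-X_{k+1})(-\sigma,B_\sigma)\big).
\]
Let $\eta$ be the first time at which $k_\sigma=K$ (a \emph{bottom exit}), $|B_\sigma|=T$ (a \emph{side exit}), or $\sigma=\sigma_0$. We write $\mathbf E$ for expectation over the walk alone, and $\E$ for expectation over everything. Functions of $(\tau,k,t)$ are evaluated along the walk at $(-\sigma,k_\sigma,B_\sigma)$, and a subscript indicates the value of $\sigma$.
\end{definition}

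\begin{lemma}\label{coupling}
The following statements hold, uniformly in $\ep$ and in the box measure.
\begin{enumerate}
\item[(a)] $\|\cN\|_p\le C_pT^{11/20}$ for all $p\ge1$.
\item[(b)] Let $\tilde X$ be a second such ensemble, evolved with the same interaction and the same noise, and let $z=\tilde\psi-\psi$. There is a function $D\ge0$ of $(\tau,k,t)$ such that, for every smooth $\chi(\sigma,t)$,
\[
\mathbf E(\chi z)_\eta-(\chi z)_0=\mathbf E\int_0^\eta\big(\chi D+2\chi'z'+(\partial_\sigma\chi+\chi'')z\big)\,d\sigma .
\]
In particular, $z_0\le\mathbf Ez_\eta$.
\item[(c)] Let $F_k(\sigma,t)=M_k^{-1}\sum_{j\le k}m_jf_j(\sigma,t)$ be absolutely continuous in $t$, with $|f_k|+\sqrt k|F_k|\le1$ for $k\le K$ and $\mathbf E\int_0^\eta|F'|\,d\sigma<\infty$. If $\sigma_0\ge1$, then for every realization of the evolution
\[
\Big|\mathbf E\int_0^\eta F'\,d\sigma\Big|\le C\sqrt{\sigma_0}\,T^{1/10}.
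\]
\end{enumerate}
\end{lemma}

\begin{remark}
The walk depends on $X$ only, so (b) compares $X$ with all other solutions along a single walk. Part (c) says that the occupation measure of the walk is smooth in $t$. Neither statement requires a bound on the jump rates, which degenerate as $\ep\to0$.
\end{remark}

\section{Convergence of Gibbsian line ensembles}\label{S3}

Let $X$ be a tame ensemble on $\N\times\R$. We call a scale $R$ \emph{$L$-good} if $|\bar\theta_1|\le R^2$ on $[-L^2R,L^2R]$. The following three lemmas are proved in Section \ref{S4}.

\begin{lemma}\label{key1}
There is $L_0=L_0(\Lambda)\geq 4$ such that the following holds for $L\ge L_0$ and all sufficiently large $L$-good $R$. Put $T=LR$. For $k\le T^3$ and $|t|\le3T$,
\begin{equation}\label{upper}
|\bar\theta_k(t)|\le C(k^{1/3}+R)^2,\qquad|\bar\theta_k'(t)|\le C(k^{1/3}+R).
\end{equation}
Moreover, for some $c_0=c_0(\Lambda)>0$,
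\begin{equation}\label{lower}
\E\max_{k\le T^3}\sup_{|t|\le2T}\big(2c_0k^{2/3}-\theta_k(t)\big)_+\le CR^2 .
\end{equation}
\end{lemma}

\begin{lemma}\label{key2}
Suppose that for every integer $L\ge L_0$ the set $\{n\in\N:L^n\text{ is $L$-good}\}$ has upper density one. Then $\bar\theta_k$ is concave for every $k$.
\end{lemma}

\begin{lemma}\label{key3}
Let $K\ge4$ be even and put $T=K^{5/6}$. Let $X$ and $\tilde X$ be tame, with more than $K$ curves on an interval containing $[-2T,2T]$. Suppose that on $[-T,T]$ the function $\E\psi_K-\E\tilde\psi_K$ is constant, $\bar\psi_K''\ge1/2$, and both $\E(\psi_K-\psi_1)$ and $\E(\tilde\psi_K-\tilde\psi_1)$ are at most $AK^{2/3}$.

Given $k_i<K$ and $|t_i|\le T/2$, put $\Delta=(\psi_{k_i}(t_i)-\psi_K(t_i))_{i\le d}$ and define $\tilde\Delta$ likewise. For $1$-Lipschitz $f$ and continuous $h$ with $|h|\le1$,
\begin{equation}\label{compare}
\big|\E\big[f(\Delta)h(\psi_K(-T))\big]-\E f(\tilde\Delta)\,\E h(\psi_K(-T))\big|\le C_A\,d\,K^{-1/24}.
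\end{equation}
In addition,
\begin{equation}\label{conc}
\E\big|(\psi_{K/2}-\psi_K)(0)-(\bar\psi_{K/2}-\bar\psi_K)(0)\big|\le C_AK^{-1/24}.
\end{equation}
\end{lemma}

\subsection{Proof of Theorems \ref{T1} and \ref{T3}}
The bounds on $\rho_N=\bar x_1$ are in Lemma \ref{melon}. The rest of the proof has three steps.

\step{1} We construct $\A$. By \eqref{melonmean}, for large $N$ the estimate \eqref{conc} applies to $\A^N$ whenever $4\le K\le N^{3/8}$ is a power of two. For $K=2$ it follows directly from \eqref{melonmean}. Sum these estimates and use \eqref{melonvar} at the largest such $K$. This gives
\begin{equation}\label{rigid}
\E|\psi_K^N(0)-\bar\psi_K^N(0)|\le CK^{-1/24}\qquad\text{for }K=1,2,4,\dots\text{ with }K\le N^{3/8}.
\end{equation}
In particular, $\A_1^N(0)$ is tight. The gaps at time $0$ are tight by \eqref{melonmean}, and the increments are controlled by \eqref{melonmean} and Lemma \ref{basic}(b). Hence $\A^N$ is tight.

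Let $\A$ be a subsequential limit. It is tame, and it is $U^*$-Gibbs by Lemma \ref{closure}. Moments converge by log-concavity. So $\E\A_1(0)=0$, all its functions $\bar\theta_k$ are constant and at most $Ck^{2/3}$, and it satisfies \eqref{rigid} for all powers of two.

\step{2} Let $X$ be a tame ensemble on $\N\times\R$ all of whose $\bar\theta_k$ are constant. We show that it has the law of $\A+\zeta$. All large scales are good, so $\bar\theta_K\le CK^{2/3}$ for large $K$ by Lemma \ref{key1}. Thus Lemma \ref{key3} applies with $\tilde X=\A$. Let $K\to\infty$ along powers of two, and put $\zeta_K=\E\tilde\psi_K(-T)-\psi_K(-T)$. Since $T/K\to0$, Lemma \ref{basic}(b) and \eqref{rigid} give, for fixed $t$,
\[
\psi_K(t)=\E\tilde\psi_K(t)-\zeta_K+o(1),\qquad\tilde\psi_K(t)=\E\tilde\psi_K(t)+o(1)\qquad\text{in }L^1.
\]
By \eqref{compare}, the finite-dimensional distributions of $\psi+\zeta_K$ converge to those of $\tilde\psi$, and they become independent of $\zeta_K$. It follows that $\zeta_K$ is tight. Passing to a subsequence, we find that $\psi$ has the law of $\tilde\psi-\zeta$ with $\zeta$ independent of $\tilde\psi$. This is the claim.

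Now let $X$ be another subsequential limit of $\A^N$, or let $X(t)=\A(t+u)+ut+u^2/2$ for some $u\in\R$. In both cases $\psi_K(0)-\bar\psi_K(0)\to0$ along powers of two, so $\zeta$ is constant. Since $\E X_1(0)=0$, we get $\zeta=0$. This proves Theorem \ref{T3} and Theorem \ref{T1}(i).

\step{3} Let $X$ be as in Theorem \ref{T1}(ii). Let $\mathcal F_n$ be generated by its values outside $\{1,\dots,n\}\times(-n,n)$, and let $\mu$ be the conditional law of $X$ given $\bigcap_n\mathcal F_n$. By reverse martingale convergence, $\mu$ is almost surely the weak limit of the conditional laws given $\mathcal F_n$, which are box measures. So $\mu$ is tame. In this step, bars denote expectation under $\mu$.

By Lemma \ref{basic}(b) and \eqref{hyp}, $\bar\theta_1(t)/t\to0$ in probability. Therefore the convex functions $R^{-2}\bar\psi_1(Rt)$ converge to $t^2/2$ in probability as $R\to\infty$, pointwise and hence locally uniformly. So $\PP(L^n\text{ is $L$-good})\to1$ for each $L$. Passing to almost surely convergent subsequences, we see that $\mu$ almost surely satisfies the hypothesis of Lemma \ref{key2}, and that $\liminf|\bar\theta_1(t)/t|=0$ at both $+\infty$ and $-\infty$.

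By Lemma \ref{key2}, $\bar\theta_1$ is concave, so it is constant. Each $\bar\theta_k$ is concave and bounded below by $\bar\theta_1$, so it is constant too. By Step 2, $\mu$ is the law of an independent shift of $\A$. This property is preserved by averaging over $\mu$. \qed

\subsection{Proof of Theorem \ref{T2}}
Let $\mu^N$ be the conditional law of $X^N$ given its last curve and its endpoints. It is a random box measure, and bars now denote expectation under it. The variable $X_1^N(0)$ is tight and conditionally log-concave, so its conditional mean and variance are tight.

Fix $k$ and $\delta>0$. As in Step 3 above, Assumption 3 implies the following for all large $R$ and then all large $N$. With probability at least $1-\delta$, the scale $R$ is $L_0$-good for $\mu^N$ and the conditional variance of $X^N_1(0)$ is at most $R$. On this event, Step 1 of the proof of Lemma \ref{key1} applies to $\mu^N$. Indeed, that step uses the specific interaction only through one fixed box measure with $k$ curves, and this converges by Lemma \ref{basic}(d). We obtain $|\bar\theta_k|\le CR^2$ on $[-R,R]$.

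Thus the convex functions $\bar\psi_k$ are tight in $C(\R)$. The gaps at time $0$ are non-negative with tight conditional means, and Lemma \ref{basic}(b) controls the increments. Hence $X^N$ is tight, and so are the random measures $\mu^N$. By Skorokhod representation, every subsequential limit of $X^N$ is a mixture of weak limits of box measures. It is $U^*$-Gibbs by Lemma \ref{closure}, and it satisfies \eqref{hyp} by Assumption 3. Theorem \ref{T1} completes the proof. \qed

\section{Proof of three key lemmas}\label{S4}

\subsection{Proof of Lemma \ref{key1}}
Let $\mathsf E$ be the event that, for all $k\le T^3$ and $|t|\le LT$,
\[
|\theta_1(t)|\le2R^2,\qquad\big|\theta_k(t)-\bar\theta_k(t)-\theta_k(0)+\bar\theta_k(0)\big|\le R .
\]
By Lemma \ref{basic}(b) and Kolmogorov's criterion, $\PP(\mathsf E^c)\le R^{-100}$ for large good $R$. We write $r=k^{1/3}$.

\step{1} We prove \eqref{upper}, using only that $\PP(\mathsf E^c)\le1/100$. Let $\ell=A(r+R)$ for a large constant $A$, and let $L_0=2A+4$. Suppose that $\bar\theta_k(t_0)>2\ell^2$ for some $k\ge2$ and $|t_0|\le4T$. Since $\bar\theta_k''\ge-1$, we have $\bar\theta_k\ge3\ell^2/2$ on an interval $I$ of length $\ell$ with endpoint $t_0$. Let $\lambda$ be the chord of $-t^2/2$ over $I$, and set
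\[
\mathsf B=\{X_k\le\lambda\text{ on }I,\ \ X_1\le\lambda+2R^2\text{ at the endpoints of }I\}.
\]
Since $X_k\le-t^2/2-\theta_k$, the event $\mathsf B$ contains $\mathsf E\cap\{\theta_k(0)\ge\bar\theta_k(0)\}$. By log-concavity, $\PP(\mathsf B)\ge1/3$.

By Lemmas \ref{melon} and \ref{basic}(b), a box measure with $k$ curves on $I$, no floor and endpoints near $0$ stays in $[-h,h]$ with probability at least $9/10$, where $h=C\sqrt{k\ell}$. Add $\lambda+2R^2+h$ to these curves, and condition on the last one. If it lies above $\lambda$, then on $\mathsf B$ the remaining curves dominate the conditional law of $X_1,\dots,X_{k-1}$ on $I$, by Lemma \ref{basic}(a). So, given $\mathsf B$, with probability at least $8/9$ the value of $\theta_1$ at the midpoint of $I$ is at least $\ell^2/8-2R^2-2h$. For large $A$ this exceeds $2R^2$, because $h\le CA^{-3/2}\ell^2$. Hence $\PP(\mathsf E^c)\ge8/27$, a contradiction.

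Together with $\bar\theta_k\ge\bar\theta_1\ge-R^2$, this proves the first bound in \eqref{upper} for $|t|\le4T$. The second follows from the first and $\bar\theta_k''\ge-1$, applied on intervals of length $\max(r,R)$.

\step{2} We prove \eqref{lower}. Let $a$ be a small constant, let $ar^2\ge R^2$ and $n=\lfloor k/2\rfloor$, and let $|t_0|\le2T$ be an integer. On $\mathsf E\cap\{\theta_k(t_0)\le ar^2\}$, the bound \eqref{upper} gives $\theta_k(t_0\pm ar)\le Car^2$. The depths $-X_j-t^2/2$ increase with $j$, are at least $-2R^2$, and have weighted average $\theta_k$. So this event is contained in
\[
\mathsf B=\{X_n(t)\ge-t^2/2-C_1ar^2\text{ for }t=t_0\pm ar\},
\]
where $C_1$ does not depend on $a$.

Given $\mathsf B$, resample the top $n$ curves between these two times. Remove their floor and lower their endpoints to the values appearing in $\mathsf B$. By Lemmas \ref{basic}(a) and \ref{melon}, with conditional probability at least $1/e$,
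\[
X_1(t_0)+t_0^2/2\ge c\sqrt{nar}-C_1ar^2-a^2r^2/2>2ar^2\ge2R^2,
\]
provided $a$ is small. Thus $\PP(\mathsf B)\le eR^{-100}$.

Take a union bound over $k$ and $t_0$, and use $\mathsf E$ and \eqref{upper} between integer times. Outside an event of probability $R^{-90}$, we get $\theta_k(t)\ge ar^2-CR^2$ for all $k\le T^3$ and $|t|\le2T$. (If $ar^2<R^2$, this already holds on $\mathsf E$.) On the exceptional event, use $\theta_k\ge\theta_1$ and the Cauchy--Schwarz inequality. \qed

\subsection{Proof of Lemma \ref{key2}}
Fix $s\in(0,1]$. Let $\hat\theta_k$ be the convolution of $\bar\theta_k$ with the probability density $s^{-2}(s-|t|)_+$, and put
\[
V_k(t)=\hat\theta_k'(t)=\frac1{s^2}\int_0^s\big(\bar\theta_k(t+u)-\bar\theta_k(t-u)\big)du,\qquad Q_k=V_k'=\frac{\delta_s^2\bar\theta_k}{s^2}.
\]
It suffices to prove that $Q\le0$. Let $q(R)$ be the supremum of $\max(Q,0)$ over $\mathcal D_R=\{k\le R^3,\ |t|\le R\}$.

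Fix $L\ge L_0$ and a large $L$-good $R$. Put $T=LR$, $K=\lfloor T^3\rfloor$ and $\sigma_0=R^2$. Replace $X$ by a soft approximation as in Section \ref{S22}, for which \eqref{upper} and \eqref{lower} persist and $Q$ changes by at most $1/R$ on $\{k\le K,\ |t|\le3T\}$. Start the walk at a point $x=(k_0,t_0)\in\mathcal D_R$. The symbols $O$ and $o$ refer to $R\to\infty$ and may depend on all other parameters, whereas $C$ still depends only on $\Lambda$. By \eqref{upper},
\begin{equation}\label{Vbound}
|V_k(t)|\le C(k^{1/3}+R)\quad\text{for }k\le K,\ |t|\le T,\qquad\text{and}\qquad q(T)=O(R).
\end{equation}

\step{1} We prove the sub-mean-value inequality
\begin{equation}\label{MV}
Q(x)\le\frac1{R^2}\int_0^{R^2}\E Q(Y_{\eta\wedge\sigma})\,d\sigma+Cs^{-2}e^{-L^2/8}+o(1).
\end{equation}
Fix $\sigma<R^2$. At the time $\tau=-\sigma$, start two further solutions from the translates $X(-\sigma,\cdot\pm s)$ of the current configuration, each with its own frozen exterior. Let $z^\pm$ be the corresponding differences. Lemma \ref{coupling}(b), with duration $\sigma$, gives
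\[
\delta_s^2\bar\psi(x)\le\E(z^++z^-)_{\eta\wedge\sigma}.
\]
We estimate the difference $z^++z^--\delta_s^2\bar\psi$ at the stopping point in three cases.

At a bottom exit, it is bounded by $CK^{-1/2}$ times the sum of the variables $\cN$ of the three solutions. This has expectation $o(1)$ by Lemma \ref{coupling}(a).

At a side exit, the values are frozen, so the difference equals $\delta_s^2\xi_k(-\sigma,\pm T)$ for some $k$. Its fourth moment is at most $Ck^{-2}$, so its maximum over $k$ has bounded expectation. For every realization of the evolution, a side exit has probability at most $Ce^{-L^2/8}$.

If $\eta>\sigma$, the difference equals $\delta_s^2\xi(-\sigma,Y_\sigma)$. This is $F'$ for
\[
F_k(\sigma,t)=\int_0^s\big(\xi_k(-\sigma,t+u)-\xi_k(-\sigma,t-u)\big)du .
\]
By Lemma \ref{coupling}(a) and (c), the average over $\sigma\in[0,R^2]$ of its contribution is $O(R^{-1}T^{1/10}T^{11/20})=o(1)$. This proves \eqref{MV}.

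\step{2} We derive two weighted estimates. Let $\chi(\sigma,t)$ be deterministic and smooth, with
\[
|\chi|+R|\chi'|+R^2(|\partial_\sigma\chi|+|\chi''|)=O(1)\quad\text{on }[0,R^2]\times[-T,T].
\]
Define the linear functional
\[
\I(\chi,F)=\E\Big[(\chi F)_\eta-(\chi F)_0-\int_0^\eta\big(2\chi'F'+(\partial_\sigma\chi+\chi'')F\big)d\sigma\Big].
\]
Lemma \ref{coupling}(b) says that $\I(\chi,z)=\E\int_0^\eta\chi D\,d\sigma$. It\^o's formula gives $\I(\chi,t)=0$ and $\I(\chi,t^2/2)=\E\int_0^\eta\chi\,d\sigma$. Since $\chi'\xi'=(\chi'\xi)'-\chi''\xi$, Lemma \ref{coupling}(a) and (c) give $\I(\chi,\xi)=O(R^{2/3})$. The same holds for the field $\tilde\xi$ of any other solution.

For $|u|\le s$, start a solution at $\tau=-R^2$ from the translate $X(-R^2,\cdot+u)$. Let $z^u$ and $D^u$ be as in Lemma \ref{coupling}(b). Then $z^u_k=\bar\psi_k(\cdot+u)-\bar\psi_k+\tilde\xi_k-\xi_k+\xi_k(-R^2,-T+u)$. The last term does not depend on $t$ and is at most $\cN$ in absolute value. Hence
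\begin{equation}\label{shift}
\I\big(\chi,\bar\psi(\cdot+u)-\bar\psi\big)=\E\int_0^\eta\chi D^u\,d\sigma+O(R^{2/3}).
\end{equation}
Take $\chi=1$ and add the identities for $u$ and $-u$. By convexity, $0\le\delta_u^2\bar\psi\le\delta_s^2\bar\psi$, so
\[
\E\int_0^\eta(D^u+D^{-u})\,d\sigma=O(R^{2/3}+q(T)).
\]
Both $D^u$ and $D^{-u}$ are non-negative. So the right side of \eqref{shift} obeys the same bound for every $\chi$ as above. Integrating over $u$, we obtain the first estimate,
\begin{equation}\label{idV}
\I(\chi,V)=O(R^{2/3}+q(T)).
\end{equation}

For the second estimate, let $\tilde X$ be a soft approximation of $\gamma^{-1/3}\A^N(\gamma^{2/3}t)$, started independently of $X$. Here $N=\lceil T^4\rceil$ and $\gamma=\gamma(\Lambda)$ is large. By \eqref{melonmean}, for $k\le K$ and $|t|\le T$,
\[
\E\tilde\psi_k(t)=a_k+\gamma t^2/2+e_k(t),\qquad|a_k|\le c_0k^{2/3},\qquad|e_k|+R|e_k'|=O(R^{4/3}).
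\]
Define
\[
\Phi_k(t)=\bar\theta_k(t)+\big(\psi_k(-T)-\bar\psi_k(-T)\big)-a_k-\big(\tilde\psi_k(-T)-\E\tilde\psi_k(-T)\big).
\]
Then $\Phi'=\bar\theta'$ and $\tilde\psi-\psi=-\Phi+(\gamma-1)t^2/2+e+\tilde\xi-\xi$. Since $D\ge0$, we get
\begin{equation}\label{idPhi}
\I(\chi,\Phi)\le C\,\E\int_0^\eta\chi\,d\sigma+O(R^{4/3})\qquad\text{if }\chi\ge0 .
\end{equation}
By \eqref{upper}, \eqref{lower}, \eqref{melonvar} and Lemma \ref{coupling}(a), there is a random variable $\Xi\ge0$, not depending on the walk, such that
\begin{equation}\label{Phibounds}
\E\Phi(x)\le CR^2,\qquad\E\Xi\le CR^2,\qquad\Phi_k(t)\ge c_0k^{2/3}-\Xi\quad\text{for }k\le K,\ |t|\le2T .
\end{equation}

\step{3} We show that $Q$ is bounded above. Taking $\chi=1$ in \eqref{idPhi} and using \eqref{Phibounds} gives $\E k_\eta^{2/3}\le CR^2$. So a bottom exit has probability at most $CL^{-2}$, and $\PP(\eta<R^2)\le CL^{-2}$. Taking $\chi=(t-t_0)/R$ in \eqref{idV} and using \eqref{Vbound} gives $\E\int_0^\eta Q\,d\sigma=O(R^2)$. Inserting both bounds in \eqref{MV}, we find that for all large $L$-good $R$
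\begin{equation}\label{rec}
q(R)\le C_{s,L}+CL^{-2}q(LR).
\end{equation}
Choose an integer $L\ge L_0$ with $CL^{-2}\le L^{-3/2}$, and fix a large $n_0$. By hypothesis, there are arbitrarily large $n$ for which at least $4n/5$ of the scales $L^{n_0},\dots,L^n$ are $L$-good. Apply \eqref{rec} at these scales, the monotonicity of $q$ at the others, and \eqref{Vbound} at the last good one. This gives
\[
q(L^{n_0})\le2C_{s,L}+L^{-6n/5}\,O(L^n).
\]
Letting $n\to\infty$ and then $n_0\to\infty$ shows that $q_*=\sup_{k,t}Q_k(t)$ is finite.

\step{4} Suppose that $q_*>0$. We choose, in this order, a large $b$, a large integer $L$, a point $x$ at which $Q$ is very close to $q_*$, and a large $L$-good $R$. The error $1/R$ in $Q$ caused by the soft approximation is absorbed in the estimates below. Put
\[
\beta=b/R,\qquad\chi=\exp\big(\beta(t-t_0)-\beta^2\sigma\big),\qquad\alpha=2\beta\sigma .
\]
Let $\E^\beta$ be expectation after tilting the walk by the martingale $\chi$. Under it, $B$ has drift $2\beta$, and the law of the evolution is unchanged. By \eqref{MV},
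\[
\E\int_0^\eta(q_*-Q)\,d\sigma\le R^2\big(q_*-Q(x)+Cs^{-2}e^{-L^2/8}+o(1)\big).
\]
Since $\chi\le e^{2bL}$, our choices can be made so that
\begin{equation}\label{near}
\E^\beta\int_0^\eta(q_*-Q)\,d\sigma\le R^2/b^2 .
\end{equation}

The function $\bar\psi_k$ is convex and $\delta_s^2\bar\psi_k$ is bounded. So $\hat\theta-\bar\theta$ and $V-\bar\theta'$ are $O(1)$. Apply \eqref{idPhi} with the weight $\chi$, and \eqref{idV} with the weight $\alpha\chi/R$. Since $\partial_\sigma\chi+\chi''=0$, we get
\[
\E^\beta\Phi_\eta\le CR^2+2\beta\,\E^\beta\int_0^\eta V\,d\sigma,\qquad\E^\beta(\alpha V)_\eta=2\beta\,\E^\beta\int_0^\eta(V+\alpha Q)\,d\sigma+O(R^{5/3}).
\]
We also have $\alpha_\eta^2/2=2\beta\int_0^\eta\alpha\,d\sigma$ and $2\beta\alpha\le4b^2$. Together with \eqref{near}, these give
\[
\E^\beta\big(\Phi-\alpha V+q_*\alpha^2/2\big)_\eta\le CR^2+2\beta\,\E^\beta\int_0^\eta\alpha(q_*-Q)\,d\sigma\le CR^2 .
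\]
Since $\hat\theta''\le q_*$, the expression on the left is at least $\Phi_{k_\eta}(B_\eta-\alpha_\eta)-O(1)$. Here $|B_\eta-\alpha_\eta|\le2T$ once $L\ge2b$. So \eqref{Phibounds} yields
\begin{equation}\label{shallow}
\E^\beta k_\eta^{2/3}\le CR^2,
\end{equation}
with $C$ independent of $b$ and $L$. In words, the tilt does not push the walk to larger depths.

By \eqref{shallow}, a bottom exit has tilted probability at most $CL^{-2}$. A side exit is also unlikely when $L$ is large compared with $b$. Hence $\E^\beta\eta\ge R^2/2$. Now \eqref{idV} with the weight $\chi$, together with \eqref{near} and \eqref{Vbound}, gives
\[
\E^\beta V_\eta=V(x)+2\beta\,\E^\beta\int_0^\eta Q\,d\sigma+O(R^{2/3})\ge(bq_*-C)R .
\]
On the other hand, \eqref{Vbound} and \eqref{shallow} give $\E^\beta V_\eta\le CR$. Thus $bq_*\le C$, which is false for large $b$. We conclude that $q_*\le0$. \qed

\subsection{Proof of Lemma \ref{key3}}
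Let $X^\circ$ be the watermelon with $K$ curves on $[-2T,2T]$. Replace $X$, $\tilde X$ and $X^\circ$ by soft approximations. Start them independently, and evolve them with the same noise for the duration $\sigma_0=T^3$. Start the walk of $X$ at $x=(k_0,t_0)$, where $k_0<K$ and $|t_0|\le T/2$.

Consider the frozen values at $t=\pm T$ and the values at $(\tau,t)=(0,t_0)$. Let $G$ be the maximum of $|\psi_k-\psi_K|$ and $|\tilde\psi_k-\tilde\psi_K|$ over these three points and all $k\le K$. Let $G^\circ$ be the corresponding maximum of $|\psi_k^\circ|$, and let $\mathcal E=K^{-1/2}(\cN+\tilde\cN+\cN^\circ)$. Before the soft approximation, $0\le\psi_K-\psi_k\le\psi_K-\psi_1$, and the last variable is log-concave. With Lemmas \ref{melon} and \ref{coupling}(a), this gives
\[
\|G\|_2\le C_AK^{2/3},\qquad\|G^\circ\|_2\le C\sqrt{KT}=CK^{11/12},\qquad\|\mathcal E\|_2\le CK^{-1/24}.
\]
The event $\eta=\sigma_0$ has probability at most $Ce^{-cT}$. On it, the two functions considered below are bounded above by variables of polynomial size in $L^2$. We absorb its contribution into $\mathcal E$.

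Let $p$ be the probability of a side exit, given the evolution. Let $\lambda(t)$ be a tangent line to $\bar\psi_K$ at $t_0$, shifted by the frozen constant $\psi_K(-T)-\bar\psi_K(-T)$. Since $\lambda(B_\sigma)$ is a martingale, the inequality $z_0\le\mathbf Ez_\eta$ holds for $z=\psi^\circ-\psi+\lambda$. Put $S=C(G+G^\circ+\mathcal E)$. Then $z_0\ge-S$, and $z_\eta\le S$ at a bottom exit. At a side exit $z_\eta\le S-T^2/16$, because $\bar\psi_K''\ge1/2$. Hence $p\le CS/T^2$ and $\|p\|_2\le C_AK^{-3/4}$.

Next take $z=\tilde\psi-\psi-(\tilde\psi_K-\psi_K)(-T)$. Since $\E\tilde\psi_K-\E\psi_K$ is constant, $|z|\le C\mathcal E$ at index $K$. At a side exit, $z\le2G+C\mathcal E$. Thus $z_0\le2Gp+C\mathcal E$, and $\E[Gp]\le C_AK^{-1/12}$. Exchange the roles of $X$ and $\tilde X$ in the same coupling. At $\tau=0$ we obtain
\begin{equation}\label{close}
\E|\Delta-\tilde\Delta|\le C_A\,d\,K^{-1/24}.
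\end{equation}

The vector $\tilde\Delta$ is independent of the frozen values of $X$, so \eqref{close} implies \eqref{compare}. For \eqref{conc}, let $\tilde X$ have the law of $X$, and let $\Delta=(\psi_{K/2}-\psi_K)(0)$. By \eqref{close}, the conditional mean of $\Delta$ given the frozen values is within $C_AK^{-1/24}$ of $\E\Delta$ in $L^1$. By Lemma \ref{basic}(b), its conditional standard deviation is at most $C\sqrt{T/K}=CK^{-1/12}$. Both conclusions survive the removal of the soft approximation. \qed

\section{Langevin coupling lemma}\label{S5}

We prove the three parts of Lemma \ref{coupling} in turn.

\step{1} We prove (a). Let $u$ be one of the fields $\xi_k^X$ or $\sqrt k\,\xi_k$. By stationarity and Lemma \ref{basic}(b), $\|u(\tau,t)-u(\tau,t')\|_p\le C_p|t-t'|^{1/2}$.

Let $\phi$ be smooth and supported in $(-T,T)$. By \eqref{SPDE}, the increment of $\int\phi u\,dt$ over $[\tau,\tau']$ is the time integral of a function of the configuration, plus a centered Gaussian of variance at most $C|\tau-\tau'|\|\phi\|_2^2$. By reversibility, minus this increment equals the same time integral plus another such Gaussian. So the increment is half the difference of the two Gaussians.

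Let $h=|\tau-\tau'|^{1/2}\le1$ and $|t|<T$. Choose $\phi$ to be a probability density supported within distance $h$ of $t$, with $\|\phi\|_2^2\le C/h$. The two bounds above give $\|u(\tau,t)-u(\tau',t)\|_p\le C_p|\tau-\tau'|^{1/4}$. For $|t|\ge T$ this is trivial. By Kolmogorov's criterion, for large $p$ the supremum of $|u|$ over a unit square has $L^p$ norm at most $C_pT^{1/2}$. There are at most $CT^7$ choices of the index and the square. So $\|\cN\|_p\le C_pT^{1/2+7/p}$, which gives (a).

\step{2} We prove (b). Let $y_k=X_k-X_{k+1}$. When \eqref{SPDE} is summed with the weights $m_j$, the interaction terms telescope. The noise cancels in the difference of two solutions. So for $k<K$
\[
\partial_\tau z_k=z_k''+\frac{U_k'(\tilde y_k)-U_k'(y_k)}{M_k},\qquad\tilde y_k-y_k=\frac{M_{k+1}}{m_{k+1}}(z_{k+1}-z_k)+\frac{M_{k-1}}{m_k}(z_{k-1}-z_k).
\]
Let $\mathcal G$ be the jump part of the generator in Definition \ref{walk}. We obtain
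\[
\partial_\tau z=z''+\mathcal Gz-D,\qquad D_k=\frac{U_k'(y_k)+U_k''(y_k)(\tilde y_k-y_k)-U_k'(\tilde y_k)}{M_k}.
\]
Since $U_k'$ is concave, $D\ge0$.

Each $z_k$ is continuous up to the boundary, and solves a heat equation with a bounded, locally H\"older source. So it is a classical solution in the interior. By It\^o's formula, $z-\int_0^\sigma D$ is a bounded martingale along the walk up to time $\eta$. In particular, $\mathbf E\int_0^\eta(z')^2d\sigma<\infty$. It\^o's formula for $\chi z$ now gives (b).

\step{3} We prove (c). Kill the walk at $t=\pm T$, and let it continue without jumps once it has reached the index $K$. Let $\Gamma_k(\sigma,t)$ be its density, and put $\pi_j=\sum_{k=j}^K\Gamma_k/M_k$. Summing the forward equation gives
\[
\partial_\sigma\pi_j=\pi_j''+\frac{J_{j-1}-J_j}{m_j},\qquad J_j=\kappa_j(\pi_j-\pi_{j+1}),\qquad J_0=J_K=0,
\]
with $\pi_j=0$ at $t=\pm T$. The sum $\sum_jm_j\pi_j=\sum_k\Gamma_k$ has integral at most $1$ and is bounded by $C\sigma^{-1/2}$.

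Let $p=21/20$ and $I(\sigma)=\sum_jm_j\int\pi_j^{p-2}(\pi_j')^2dt$, where the integrand is zero when $\pi_j=0$. The equation is in divergence form and $\kappa_j\ge0$, so
\[
\frac d{d\sigma}\sum_jm_j\int\pi_j^p\,dt\le-p(p-1)I(\sigma).
\]
Therefore $\int_u^{\sigma_0}I\,d\sigma\le Cu^{-(p-1)/2}$. Summing over dyadic $u$ gives $\int_0^{\sigma_0}\sqrt I\,d\sigma\le C\sqrt{\sigma_0}$.

We have $\int\pi_K\,dt\le1/M_K$ and $(KT)^{(p-1)/2}\le T^{1/10}$. So the Cauchy--Schwarz and H\"older inequalities give
\[
\sum_jm_j\int|\pi_j'|\,dt\le C\sqrt I\,T^{1/10},\qquad\int|\pi_K'|\,dt\le C\sqrt I\,K^{-1/2}T^{1/10}.
\]
Finally, integration by parts in $t$ and summation by parts in $k$ give
\[
\sum_{k<K}\int\Gamma_kF_k'\,dt=-\sum_{j\le K}m_j\int\pi_j'f_j\,dt+M_K\int\pi_K'F_K\,dt .
\]
The right side is at most $C\sqrt I\,T^{1/10}$ in absolute value. Integrating over $\sigma$ proves (c). \qed

\section{Estimates on watermelons}\label{S6}

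\subsection{Proof of Lemma \ref{melon}}
For a probability density $\nu$ on the chamber $\{x_1>\dots>x_N\}$ with $\sqrt\nu\in H_0^1$, define the energy
\[
\mathsf H(\nu)=\sum_{k\le N}\frac1{2m_k}\int(\partial_k\sqrt\nu)^2+\int\Big(\sum_{k\le N}\frac{m_kx_k^2}2+\sum_{k<N}\frac{g_k}{y_k^2}\Big)\nu,\qquad y_k=x_k-x_{k+1}.
\]

\step{1} We construct $\W^N$. The Schr\"odinger operator of this energy has compact resolvent and a positive ground state, whose square minimizes $\mathsf H$. Let $x(u)$, $u\in\R$, be the associated stationary diffusion. By the Feynman--Kac formula, its bridges are Ornstein--Uhlenbeck bridges reweighted by \eqref{weight}. Set $\W^N(t)=\sqrt{1-t^2}\,x(\operatorname{artanh}t)$. This change of variables turns Ornstein--Uhlenbeck bridges into Brownian bridges, and preserves the integrals of $y_k^{-2}$.

So on $[-1+\delta,1-\delta]$ the law of $\W^N$ is a mixture of box measures, whose endpoints tend to $0$ in probability as $\delta\to0$. By Lemma \ref{basic}(a), two box measures whose endpoints differ by at most $\ep$ dominate each other after a shift by $\ep$. Hence $\W^N$ is the limit of any sequence of box measures with endpoints tending to $0$. The formula for the mean holds with $\bar x_k=\E x_k(0)$. Lemma \ref{basic}(b) gives $\Var x_k\le1/(2m_k)$.

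\step{2} We prove the lower bound. A product of $N$ bumps with width and spacing of order $N^{-1/2}$ has energy at most $CN^2$. By the inequalities of Hardy and Jensen, the minimizer satisfies $\sum_k\bar y_k^{-2}\le\sum_k\E y_k^{-2}\le CN^2$. Put $d_k=\min(k,N-k)$. H\"older's inequality gives
\[
\sum_k|\bar x_k|\ge\sum_kd_k\bar y_k\ge\Big(\sum_kd_k^{2/3}\Big)^{3/2}\Big(\sum_k\bar y_k^{-2}\Big)^{-1/2}\ge cN^{3/2}.
\]
Let $\Pi_k=\sum_{j\le k}m_j\bar x_j$. The center of mass of $\W^N$ is a free bridge, so $\Pi_N=0$. The sequence $\Pi_k$ is concave as a function of $M_k$, with maximum $\frac12\sum_jm_j|\bar x_j|$. Hence $\Pi_k\ge cd_k\sqrt N$. In particular, $\bar x_1\ge c\sqrt N$.

\step{3} We bound the gap $\bar y_k$ for $k\le N/2$. Let $a=(k\sqrt N)^{-1/3}$, and suppose that $d=\bar y_k-a>0$. We build a trial density from three independent pieces. Sample $(x_{k+1},\dots,x_N)$ and $(y_1,\dots,y_{k-1})$ from their marginals under the minimizer. Sample $y_k$ from a fixed smooth bump on $(0,\infty)$, dilated to have mean $a$. Then translate so that the expected center of mass is $0$.

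Passing to a marginal does not increase Fisher information, and mixed terms vanish for a product of real functions. So the kinetic and interaction energies increase by at most $Ca^{-2}$. The sum $\frac12\sum_jm_j\Var x_j$ increases by at most $Ck$. With $m_*=M_k(M_N-M_k)/M_N$, the sum $\frac12\sum_jm_j\bar x_j^2$ changes by
\[
-d\,\Pi_k+m_*d^2/2\le-d\,\Pi_k/2 .
\]
The inequality holds because $\Pi_k/m_*$ is the expected distance between the centers of mass of the two groups, which is at least $d$. Minimality gives $d\le C(a^{-2}+k)/\Pi_k$, and so $\bar y_k\le Ck^{-1/3}N^{-1/6}$.

The same argument applies from the bottom for $k>N/2$. Summing over $k$ and using $\Pi_N=0$ gives the remaining two bounds. \qed

\subsection{Proof of Theorem \ref{T4}}
In this proof, $c$ and $C$ are absolute constants, $\ep\le1/2$, and $N$ is large depending on $\ep$. For $n$ particles of unit mass with $g\equiv0$, the minimal energy is $\mathsf H_n=n^2/2$, and the minimizer is the GUE eigenvalue density. Let $x^*$ be its top particle for $n=N-1$. By the Tracy--Widom limit \cite{TW} and log-concavity,
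\begin{equation}\label{GUE}
\E|x^*-\sqrt{2N}|\le CN^{-1/6}.
\end{equation}
Let $x=\W^N(0)$ for the masses of the theorem. Removing the top curve raises the others, so $x^*$ stochastically dominates $x_2$. Also $\bar x_2>0$ by Lemma \ref{melon}.

Consider a density for $N-1$ unit masses whose top particle has bounded variance and mean $v\in[0,C\sqrt N]$. Attach a particle of mass $m\in\{\ep,1\}$ above it, at an independent distance of order $m^{-2/3}N^{-1/6}$. As in Step 3 above, this adds at most $mv^2/2+Cm^{1/3}N^{1/3}$ to the energy.

Let $\mathsf h\ge\mathsf H_{N-1}$ be the energy of the marginal law of $(x_2,\dots,x_N)$, and let $\mathsf k$ be the kinetic energy of the first particle. We attach a light particle to the GUE density, and a unit mass to this marginal. This gives
\[
\mathsf h+\mathsf k+\frac{\ep\bar x_1^2}2\le\mathsf H_{N-1}+\ep N+C\ep^{1/3}N^{1/3},\qquad\mathsf H_N\le\mathsf h+\frac{\bar x_2^2}2+CN^{1/3}.
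\]
Put $u=N-\bar x_2^2/2$. Adding the two inequalities and using $\bar x_1\ge\bar x_2$ gives $(1-\ep)u\le CN^{1/3}$. So $\bar x_2\ge\sqrt{2N}-CN^{-1/6}$. Together with \eqref{GUE} and the stochastic domination, this yields $\E|x_2-\bar x_2|\le CN^{-1/6}$.

The first inequality now gives
\[
\mathsf k+\frac\ep2(\bar x_1^2-\bar x_2^2)\le\ep u+C\ep^{1/3}N^{1/3}\le C\ep^{1/3}N^{1/3}.
\]
Hence $\bar x_1-\bar x_2\le C\ep^{-2/3}N^{-1/6}$. By the uncertainty principle, $\Var x_1\ge1/(8\ep\mathsf k)\ge c\ep^{-4/3}N^{-1/3}$.

We have shown that $\rho_N\sim\sqrt{2N}$. Letting $N\to\infty$ in Theorem \ref{T3}, we obtain
\[
\E|\A_2(0)-\E\A_2(0)|\le C,\qquad\E\A_2(0)\ge-C\ep^{-2/3},\qquad\Var\A_1(0)\ge c\ep^{-4/3}.
\]
Since $\A_1\ge\A_2$, there is an absolute constant $C$ such that $\PP\big(\A_1(0)<-C\sqrt{\Var\A_1(0)}\big)\to0$ as $\ep\to0$. The Tracy--Widom distribution gives positive mass to every half-line. So for small $\ep$ it is not an affine image of the law of $\A_1(0)$. \qed

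\begin{thebibliography}{BDKY}

\bibitem[AH]{AH} A. Aggarwal and J. Huang, \emph{Strong characterization for the Airy line ensemble}, arXiv:2308.11908.

\bibitem[BDKY]{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin, \emph{Disorder, entropy and harmonic functions}, Ann. Probab. 43 (2015).

\bibitem[BL]{BL} H. J. Brascamp and E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976).

\bibitem[CH14]{CH14} I. Corwin and A. Hammond, \emph{Brownian Gibbs property for Airy line ensembles}, Invent. Math. 195 (2014).

\bibitem[CH16]{CH16} I. Corwin and A. Hammond, \emph{KPZ line ensemble}, Probab. Theory Related Fields 166 (2016).

\bibitem[DFW]{DFW} D. Denisov, W. FitzGerald and V. Wachtel, \emph{Ordered random walks and the Airy line ensemble}, arXiv:2411.17827.

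\bibitem[DM]{DM} E. Dimitrov and K. Matetski, \emph{Characterization of Brownian Gibbsian line ensembles}, Ann. Probab. 49 (2021).

\bibitem[DPZ]{DPZ} G. Da Prato and J. Zabczyk, \emph{Ergodicity for Infinite Dimensional Systems}, Cambridge University Press, 1996.

\bibitem[DW]{DW} E. Dimitrov and X. Wu, \emph{Tightness of $(H,H^{RW})$-Gibbsian line ensembles}, arXiv preprint (2021).

\bibitem[Ev]{Ev} L. C. Evans, \emph{Classical solutions of fully nonlinear, convex, second-order elliptic equations}, Comm. Pure Appl. Math. 35 (1982).

\bibitem[FG]{FG} M. E. Fisher and M. P. Gelfand, \emph{The reunions of three dissimilar vicious walkers}, J. Stat. Phys. 53 (1988).

\bibitem[FS]{FS} T. Funaki and H. Spohn, \emph{Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model}, Comm. Math. Phys. 185 (1997).

\bibitem[Fu]{Fu} T. Funaki, \emph{Random motion of strings and related stochastic evolution equations}, Nagoya Math. J. 89 (1983).

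\bibitem[H+]{Ha} N. L. Harshman, M. Olshanii, A. S. Dehkharghani, A. G. Volosniev, S. G. Jackson and N. T. Zinner, \emph{Integrable families of hard-core particles with unequal masses in a one-dimensional harmonic trap}, Phys. Rev. X 7 (2017), 041001.

\bibitem[HS]{HS} B. Helffer and J. Sj\"ostrand, \emph{On the correlation for Kac-like models in the convex case}, J. Stat. Phys. 74 (1994).

\bibitem[HXX]{HXX} J. Huang, S. Xu and Y. Xu, \emph{Dynamical edge universality and the Airy$_\beta$ line ensemble}, arXiv:2611.25364.

\bibitem[HY]{HY} J. Huang and Z. Yang, \emph{Concentration of the half-space Airy line ensembles}, arXiv:2611.31718.

\bibitem[HZ]{HZ} J. Huang and L. Zhang, \emph{A convergence framework for Airy$_\beta$ line ensemble via pole evolution}, arXiv:2411.10586.

\bibitem[Kr]{Kr} N. V. Krylov, \emph{Boundedly inhomogeneous elliptic and parabolic equations}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).

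\bibitem[LZ]{LZ} T. Lyons and W. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988).

\bibitem[Pr]{Pr} C. J. Preston, \emph{A generalization of the FKG inequalities}, Comm. Math. Phys. 36 (1974).

\bibitem[PS]{PS} M. Pr\"ahofer and H. Spohn, \emph{Scale invariance of the PNG droplet and the Airy process}, J. Stat. Phys. 108 (2002).

\bibitem[TW]{TW} C. Tracy and H. Widom, \emph{Level-spacing distributions and the Airy kernel}, Comm. Math. Phys. 159 (1994).

\end{thebibliography}

\end{document}
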